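\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{subsection}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}

\title[Torsion and finite groups on log Calabi-Yau pairs]{Boundedness of Torsion Divisors and Finite Group Actions for log Calabi-Yau Pairs}
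\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 MSC: 14J32, 14J50, 14E30, 14C20}

\begin{document}
\maketitle

\begin{abstract}
We extend the index theorem for klt log Calabi-Yau pairs from the log canonical divisor to all numerically trivial Weil divisors. On a generalised $\epsilon$-lc Calabi-Yau pair of dimension $d$, a multiple of such a divisor, depending only on $d$ and $\epsilon$, is Cartier and algebraically trivial. We deduce this from a uniform bound for finite groups of birational automorphisms, modulo translations. As applications we prove an index theorem for generalised lc pairs, and we show that projective Calabi-Yau manifolds of a given dimension have finitely many fundamental groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Our starting point is the index conjecture. We work over $\CC$.

\begin{conj}\label{conj-index}
Fix a natural number $d$ and a DCC set $\Phi\subset[0,1]\cap\Q$. There is a natural number $n$ such that $n(K_X+B)\sim0$ for every projective lc (or slc) pair $(X,B)$ of dimension $d$ with $B\in\Phi$ and $K_X+B\sim_\Q0$.
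\end{conj}

Y. Xu \cite[Theorem 1.12]{Xu} reduced this to the case of klt varieties and to the boundedness of B-pluricanonical representations. Dimension 3 was settled in \cite{Xu,JL}. The conjecture and the boundedness of the representations have now been proved in every dimension by OpenAI \cite{OAI}; see also Hu, Liu and Shen \cite[Corollary 1.5]{HLS}.

These results bound the order of one divisor class, and the order of one character of the group $\Bir(X,B)$ of B-birational maps. We bound all numerically trivial classes and all finite subgroups. Our main result is the following.

\begin{thm}\label{thm-main}
Fix a natural number $d$ and a real number $\epsilon>0$. There is a natural number $n=n(d,\epsilon)$ with the following property. Suppose that
\begin{itemize}
\item $(X,B+M)$ is a projective generalised $\epsilon$-lc pair of dimension $d$,
\item $K_X+B+M\equiv0$, and
\item $D$ is an integral $\Q$-Cartier divisor on $X$ with $D\equiv0$.
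\end{itemize}
Then $nD$ is Cartier and $\cO_X(nD)\in\Pic^0(X)$. In particular $nD\sim0$ if the irregularity $q(X)$ is zero.
\end{thm}

No bound on the denominators of $B$ and $M$ is assumed. The theorem covers klt log Calabi-Yau pairs with DCC coefficients, and $\epsilon$-lc pairs with $-(K_X+B)$ nef. It rests on a bound for finite groups. Recall that for a klt log Calabi-Yau pair, $\Aut^0(X,B)$ is an abelian variety of dimension $q(X)$.

\begin{thm}\label{thm-groups}
Fix $d$ and a DCC set $\Phi\subset[0,1]\cap\Q$. There is $N=N(d,\Phi)$ such that for every klt log Calabi-Yau pair $(X,B)$ of dimension $d$ with $B\in\Phi$, and every finite subgroup $G\subset\Bir(X,B)$,
$$[G:G\cap\Aut^0(X,B)]\leq N.$$
In particular $|G|\leq N$ if $q(X)=0$.
\end{thm}

The link between the two theorems is the next statement. Let $\Cl^\tau(X)$ be the group of linear equivalence classes of numerically trivial integral $\Q$-Cartier divisors. Let $T(X,B)\subset\Cl^\tau(X)$ consist of the classes whose pullback by a general orbit map $\Aut^0(X,B)\to X_{\rm reg}$ is trivial.

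\begin{thm}\label{thm-T}
For $(X,B)$ as in Theorem \ref{thm-groups}, the order of $T(X,B)$ is bounded in terms of $d$ and $\Phi$, and $\Cl^\tau(X)=T(X,B)+\Pic^0(X)$.
\end{thm}

If $lB$ is integral, then $l(K_X+B)$ is $\Aut^0(X,B)$-linearised, so it belongs to $T(X,B)$. Thus the klt case of Conjecture \ref{conj-index} concerns a single element of this group. For lc pairs we prove the following.

\begin{thm}\label{thm-lc}
Let $(X,B+M)$ be a projective generalised lc pair of dimension $d$ with $K_X+B+M\equiv0$, and let $\pi\colon W\to X$ be a resolution. In each of the following cases $\pi^*(nD)$ is integral and algebraically trivial.
\begin{enumerate}
\item $D\equiv0$ is any Cartier divisor, and $n$ depends only on $d$.
\item $D=K_X+B+M$, where $B$ has coefficients in a rational DCC set $\Phi$ and $pM$ is b-Cartier, and $n$ depends only on $d,p,\Phi$.
\end{enumerate}
\end{thm}

Part (2) is the index conjecture for generalised pairs. Algebraic equivalence cannot be replaced by linear equivalence there, because $M$ can be twisted by any element of $\Pic^0(X)$. We also obtain the following.

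\begin{cor}\label{cor}
For each $d$ there is $N$ such that the following hold in dimension $d$.
\begin{enumerate}
\item If $X$ is smooth and projective with $\kappa(X)=q(X)=0$, then every finite subgroup of $\Bir(X)$ has order at most $N$.
\item If $X$ is smooth and projective with $K_X\equiv0$, then some \'etale Galois cover of degree at most $N$ is the product of an abelian variety and a simply connected variety. There are only finitely many possibilities for $\pi_1(X)$.
\end{enumerate}
\end{cor}

For K3 surfaces, (1) is classical, and the symplectic groups were classified by Mukai \cite{Muk}. Prokhorov and Shramov \cite{PS} proved it in any dimension with a constant depending on $X$. For varieties of general type there is a bound linear in the volume \cite{HMX13}, which we use in the proof.

We close with two remarks, on the hypotheses and on the method.

\begin{rem}
The assumptions on singularities are needed. Let $r$ be an odd prime.
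\begin{itemize}
\item The quotient of $\PP^2$ by $\mu_r$ with weights $(0,1,2)$ is a klt toric Fano surface whose class group has $r$-torsion. So Theorem \ref{thm-main} fails without $\epsilon$.
\item Blow up the points of $\mu_r\times\{0\}$ on $\PP^1\times\PP^1$, and let $B$ be the strict transform of the toric boundary. Then $\mu_r$, acting on the first factor, meets $\Aut^0(X,B)$ trivially. So Theorem \ref{thm-groups} fails for lc pairs.
\item The projective Stanley--Reisner scheme of a triangulated lens space $S^3/\mu_r$ is an slc threefold with $K_X\sim0$ and $H^1(\cO_X)=0$. It has a connected cyclic \'etale cover of degree $r$. So the order of $\Pic^\tau/\Pic^0$ is unbounded for slc Calabi-Yau threefolds.
\end{itemize}
Our constants are not explicit. We also do not bound the Cartier index of Weil divisors which are not numerically trivial.
\end{rem}

\begin{rem}
We do not reprove Conjecture \ref{conj-index}. We use it, together with the other two results from 2026 preprints stated in Theorem \ref{thm-input}. It gives no information on a group $G$ which fixes the volume form of a Calabi-Yau variety $V$, and that is the main case here.

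We show that the diagonal quotient $(V\times V)/G$ of a large abelian group carries divisors of unexpectedly high multiplicity. This forces a fibration, and when $q(V)=0$ we deduce that $V$ itself is fibred. On the fibres we use induction, and we bound torsion sections by a height estimate.

The use of diagonal quotients, and of a determinant vanishing along the diagonal, is modelled on OpenAI's proof of the index theorem (see \cite[Section 1]{HLS} for references). Proposition \ref{prop-dichotomy} is a variant of \cite[Lemma 3.2]{HLS}, and its method goes back to \cite{EKL,HK}. Lemma \ref{lem-torsion} is in the spirit of \cite{Fal}.
\end{rem}

Section 2 collects the results that we quote and some elementary lemmas. The theorems are proved in Section 3.

\section{Preliminary}

Varieties are projective over $\CC$ unless the context says otherwise. Boundaries and nef parts are $\Q$-divisors. We also apply results to geometric generic fibres, whose ground field is isomorphic to $\CC$.

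\subsection{Pairs}\label{ss-pairs}
For pairs and generalised pairs we follow \cite{BZ,B19}. A \emph{log Calabi-Yau pair} is an lc pair $(X,B)$ with $B\geq0$ and $K_X+B\sim_\Q0$. The group $\Bir(X,B)$ consists of the birational self-maps which preserve all log discrepancies. We write $q(X)=h^1(\cO_W)$ for a resolution $W\to X$.

A generalised klt variety $X$ has rational singularities, so $\Pic^0(X)=\Pic^0(W)$. Hence a Weil divisor on $X$ which is algebraically equivalent to zero is Cartier and lies in $\Pic^0(X)$.

If a finite group $G$ acts faithfully on $(X,B)$, then $K_X+B$ is the pullback of $K_{\bar X}+\bar B$, where $\bar X=X/G$. The coefficients of $\bar B$ have the form $1-(1-b)/e$, where $b$ is zero or a coefficient of $B$ and $e$ is a ramification index. So the quotient of a klt log Calabi-Yau pair with DCC coefficients is again such a pair.

\subsection{Minimal models and the canonical bundle formula}\label{ss-cbf}
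Let $(X,B+M)$ be generalised lc (resp. klt), and let $f\colon X\to Y$ be a contraction with $K_X+B+M\sim_\Q0$ over $Y$. By \cite{Amb04,Fil},
$$K_X+B+M\sim_\Q f^*(K_Y+B_Y+M_Y)$$
for a generalised lc (resp. klt) pair $(Y,B_Y+M_Y)$. The log discrepancy of a divisor $E$ over $Y$ is the lc threshold of $f^*E$ over the generic point of $E$. If $M=0$ and the coefficients of $B$ lie in a fixed DCC set, then so do those of $B_Y$, by the ACC for lc thresholds \cite{HMX14}.

\begin{thm}\label{thm-input}
\begin{enumerate}
\item A klt pair $(X,B)$ with $K_X+B$ pseudo-effective has a good minimal model.
\item Conjecture \ref{conj-index} holds.
\item In \ref{ss-cbf}, suppose that $M=0$ and that $B$ has coefficients in a rational DCC set $\Phi$. Then $M_Y$ can be chosen so that $pM_Y$ is b-Cartier, with $p$ depending only on $\dim X$ and $\Phi$.
\end{enumerate}
\end{thm}

Part (1) is due to OpenAI and to Hu, Ji and Liu; see \cite[Section 1]{HLS}. For (2) see \cite{OAI} and \cite[Corollary 1.5]{HLS}. Part (3) is \cite[Theorem 1.6]{HLS} combined with (2) on the generic fibre.

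Suppose that $Y$ is a curve, $M=0$, and the generic fibre is klt. Let $\omega$ be a rational relative $m$-canonical form with divisor $-mB$ on the generic fibre. A computation on a log resolution, as in \cite{BJ}, gives
\begin{equation}\label{eq-L2}
M_Y\sim_\Q\sum_{y\in Y}\mu_y\,y,\qquad\text{where}\quad\int_{X_t}|\omega|^{2/m}=|t|^{2\mu_y+o(1)}
\end{equation}
for a local coordinate $t\to0$ at $y$. This depends only on the generic fibre and commutes with finite base change. By \cite{Amb04}, $\deg M_Y\geq0$.

\subsection{Theorems on ACC and Fano varieties}

\begin{thm}[{\cite[Theorem 1.6]{BZ}, \cite[Lemma 2.48]{B19}}]\label{thm-acc}
Fix $d,p$ and a DCC set $\Phi$. Consider generalised lc pairs $(X,B+M)$ of dimension $d$ with $B\in\Phi$, $pM$ b-Cartier and $K_X+B+M\equiv0$. The coefficients of $B$ lie in a fixed finite set. The generalised klt ones with $K_X+B+M\sim_\Q0$ are generalised $\epsilon$-lc for a fixed $\epsilon>0$.
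\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{B21}, \cite[Theorem 1.1]{B23}}]\label{thm-bab}
Fix $d$ and $\epsilon>0$. The $\epsilon$-lc Fano varieties $Y$ of dimension $d$ are bounded. In particular $(-K_Y)^d$ takes finitely many values, and a fixed multiple of $-K_Y$ is very ample. If $(Y,R)$ is $\Q$-factorial and $\epsilon$-lc of dimension $d$, the coefficients of $R$ have the form $1-1/e$, and $-(K_Y+R)$ is ample, then $(-(K_Y+R))^d$ is bounded below by a positive constant.
\end{thm}

\begin{thm}\label{thm-mfs}
In \ref{ss-cbf}, suppose that $X$ is $\Q$-factorial klt of dimension $d$ and that $-K_X$ is ample over $Y$.
\begin{enumerate}
\item If $(X,B+M)$ is generalised $\epsilon$-lc, then $(Y,B_Y+M_Y)$ is generalised $\delta$-lc for some $\delta=\delta(d,\epsilon)>0$.
\item Suppose that $B$ has coefficients in a fixed finite rational set and $pM$ is b-Cartier. Then we can arrange that $l(K_X+B+M)\sim lf^*(K_Y+B_Y+M_Y)$, that $lM_Y$ is b-Cartier, and that $B_Y\in\Psi$. Here $l$ and the rational DCC set $\Psi$ depend only on $d$, $p$ and the finite set.
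\end{enumerate}
\end{thm}

Part (2) is the effective canonical bundle formula of \cite{FM}, or \cite[Theorem 1.10]{B19} if $Y$ is a point. For $M=0$, part (1) is \cite[Theorem 1.1]{Bfib}, and the general case follows from it. Indeed, let $M$ descend to $M_W$ on a log resolution $\pi\colon W\to X$. For rational $0<t<1$, the divisor $tM_W-(1-t)\pi^*K_X$ is nef and big over $Y$. So it is $\Q$-linearly equivalent over $Y$ to some $N\geq0$ with $(X,tB+\pi_*N)$ being $\epsilon/2$-lc. This pair is Calabi-Yau over $Y$, and its log discrepancies are at most those of $(X,tB+tM)$. Apply the case $M=0$ and let $t\to1$.

\subsection{Automorphisms of Calabi-Yau pairs}

\begin{thm}[{\cite[Section 4]{Amb05}, \cite{JXu}}]\label{thm-alb}
Let $(X,B)$ be a klt log Calabi-Yau pair. Then $A=\Aut^0(X,B)$ is an abelian variety and $A\to\Alb(X)$ is an isogeny. Let $K_0$ be its kernel. A fibre $(F,B_F)$ of the Albanese morphism is a connected klt log Calabi-Yau pair, and $(X,B)=(A\times(F,B_F))/K_0$.
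\end{thm}

Let $G$ be a finite group. A \emph{$G$-model} is a terminal log Calabi-Yau pair $(X,B)$, assumed klt, with a faithful regular action of $G$ such that $X/G$ is $\Q$-factorial. It is \emph{primitive} if $B=0$ and every effective divisor on $X/G$ has Iitaka dimension $0$ or $\dim X$.

\begin{lem}\label{lem-model}
Let $(X,B)$ be a klt log Calabi-Yau pair and $G\subset\Bir(X,B)$ a finite group. Then $(X,B)$ is B-birational to a $G$-model $(X',B')$, and $\Aut^0(X,B)=\Aut^0(X',B')$.
\end{lem}

\begin{proof}
Take a log resolution $W\to X$ on which $G$ acts regularly. Write the crepant sub-boundary as $B_W^+-B_W^-$, with effective parts having no common component. We may assume that $(W,B_W^+)$ is terminal. We have $K_W+B_W^+\sim_\Q B_W^-$, which is exceptional over $X$. So a $\Q$-factorial minimal model of the quotient of $(W,B_W^+)$ contracts exactly the image of $B_W^-$. Its normalisation in $\CC(X)$ is a $G$-model.

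The prime divisors of $X'$ are exactly the divisors of log discrepancy at most $1$. Hence $a\in\Aut^0(X,B)$ acts on $X'$ as an isomorphism in codimension one. It takes an ample divisor to an algebraically equivalent one, which is ample by \ref{ss-pairs}. So $a$ acts regularly. Thus $\Aut^0(X,B)\subset\Aut^0(X',B')$, and both groups have dimension $q(X)$.
\end{proof}

\begin{lem}\label{lem-group}
\begin{enumerate}
\item If a finite group acts on $(\R/\Z)^k$ by continuous group automorphisms, the number of components of the fixed subgroup is bounded in terms of $k$.
\item If all abelian subgroups of a finite group $G$ have order at most $N$, then $|G|\leq(N!)^N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The image $H\subset GL_k(\Z)$ has bounded order by Minkowski's theorem. If $x$ is fixed, then $|H|x$ lies in the image of $\sum_{h\in H}h$, which is connected and fixed. So the component group is killed by $|H|$. It has at most $k$ generators.

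(2) A maximal normal abelian subgroup of a Sylow subgroup is its own centraliser there. So Sylow subgroups have order at most $N!$, and only primes at most $N$ occur.
\end{proof}

\subsection{Multiplicities at a very general point}
Let $P$ be an ample Cartier divisor on a variety $Z$, and let $z\in Z$ be very general. Put
$$\gamma(P)=\sup\{\mult_zD\mid 0\leq D\sim_\Q P\}.$$
For $t>0$, let $\Bs_t(z)$ be the intersection of the supports of all $0\leq D\sim_\Q P$ with $\mult_zD>t$. It contains $z$, it increases with $t$, and it is a proper subset for $t<\gamma(P)$. A \emph{rational fibration} is a dominant rational map with irreducible general fibre; its fibres are always replaced by their closures.

\begin{lem}\label{lem-mult}
\begin{enumerate}
\item Let $F$ be a component of $\Bs_t(z)$ through $z$, and let $t'>t$. If $0\leq D\sim_\Q P$ and $\mult_zD>t'$, then $\mult_FD\geq t'-t$.
\item Let $n=\dim Z$, and let $F$ be a very general fibre, of dimension $j$, of a rational fibration of $Z$. Then $P^n\leq\binom nj\gamma(P)^{n-j}\,(P^j\cdot F)$.
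\end{enumerate}
\end{lem}

\begin{proof}
(1) This is the differentiation lemma of \cite[Proposition 2.3]{EKL}; see also \cite{AI}. We recall the argument. A section of $kP$ of order greater than $kt'$ at $z$ extends to a local family $s_u$ of sections of order greater than $kt'$ at $u$. Its derivatives in $u$ of order at most $k(t'-t)$ vanish on the family $\{(u,y)\mid y\in\Bs_t(u)\}$. The component of this family which gives $F$ contains the diagonal, so it dominates the second factor. Hence the $u$-directions span its normal space at a general point, and the claim follows.

(2) Resolve the fibration, so that the fibre has trivial normal bundle. Sections of $kP$ vanish along it to order at most $k\gamma(P)$. Filter $H^0(kP)$ by this order and let $k\to\infty$.
\end{proof}

\begin{lem}\label{lem-tensor}
Let $X$ be canonical of dimension $n\geq2$ with $K_X\sim0$, and let $L$ be an ample Cartier divisor.
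\begin{enumerate}
\item Uniformly in $j\geq0$, we have
$$h^0(X_{\rm reg},S^j\Omega(kL))\leq\rk(S^j\Omega)\left(\frac{L^n}{n!}k^n+O(k^{n-1})\right).$$
\item A non-zero section of $\Omega^{\otimes e}(kL)$ on $X_{\rm reg}$, with $k>0$, vanishes at a very general point $x$ to order at most $k\gamma(L)+(n-1)e$.
\end{enumerate}
\end{lem}

\begin{proof}
We use \cite[Theorem 1.3]{CP}: if $W$ is smooth and $K_W$ is pseudo-effective, every torsion-free quotient of a tensor power of $\Omega_W$ has pseudo-effective determinant.

(1) By this theorem and $K_X\sim0$, the reflexive cotangent sheaf is semistable of slope zero. So is its restriction to a curve $C\subset X_{\rm reg}$ cut out by general members of $|mL|$, for a fixed large $m$, and so are the symmetric powers of this restriction. A semistable bundle $E$ of slope $\mu$ on $C$ has no sections if $\mu<0$, and has $h^0(E)\leq(\mu+1)\rk E$ otherwise. Filtering by the order of vanishing along $C$, we bound the left side by $\rk(S^j\Omega)$ times
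$$\sum_{0\leq a\leq k/m}\binom{a+n-2}{n-2}\big((k-am)m^{n-1}L^n+1\big)=\frac{L^n}{n!}k^n+O(k^{n-1}).$$

(2) Let $\mu$ be the order at $x$. Let $W$ be obtained by resolving the singularities of $X$ and blowing up $x$, with exceptional divisor $E$ over $x$. Since $\Omega_W\cong\bigwedge^{n-1}T_W\otimes\cO(K_W)$, the section gives a non-zero map
$$\Omega_W^{\otimes(n-1)e}\to\cO_W(eK_W+kL+E'-\mu E),$$
where $E'$ lies over the singular locus of $X$. So the target is pseudo-effective. Pushing it forward to the blowup of $X$ at $x$, we see that $kL-(\mu-(n-1)e)E$ is pseudo-effective. This is the claim.
\end{proof}

\begin{lem}\label{lem-big}
Let $U$ be terminal with $K_U\sim0$, and let $h\colon U\dashrightarrow S$ be dominant. Let $D$ be the strict pullback of a general member of a very ample system $|H|$ on $S$. If $D$ is $\Q$-Cartier and big, then the components of a general fibre of $h$ are of general type.
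\end{lem}

\begin{proof}
Let $\pi\colon W\to U$ resolve $U$ and $h$. Then $K_W\sim E\geq0$, and $E$ contains every exceptional divisor. So $\pi^*D\leq h^*H+cE$ for some $c>0$, and $h^*H+cK_W$ is big. Now restrict to a general fibre.
\end{proof}

\section{Proof of main theorems}

\subsection{Primitive models}
We first show that high multiplicity on a quotient produces a fibration. It is important that the last assertion below concerns the fibres in $U$, and not only those in $U/G$.

\begin{prop}\label{prop-dichotomy}
For each $N$ there is a constant $C_N$ with the following property. Let $U$ be terminal of dimension $N$ with $K_U\sim0$, let $G\subset\Aut(U)$ be finite, and let $P$ be an ample Cartier divisor on $Z=U/G$. Suppose that $\gamma(P)^N>C_NP^N$. Then there is a rational fibration $Z\dashrightarrow S$ whose very general fibre $F$, of dimension $f$, satisfies the following:
\begin{itemize}
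\item $0<f<N$ and $\gamma(P)^{N-f}(P^f\cdot F)\leq C_NP^N$, and
\item the components of the preimage of $F$ in $U$ are not of general type.
\end{itemize}
\end{prop}

\begin{proof}
Put $\gamma=\gamma(P)$. For $t=3^{-i}\gamma$ with $1\leq i\leq N+1$, the dimension of $\Bs_t(z)$ at $z$ lies in $\{0,\dots,N-1\}$ and is monotone in $t$. So there is $a$ with $3^{-N-1}\gamma\leq a\leq\gamma/9$ such that $\Bs_a(z)$ and $\Bs_{3a}(z)$ have the same dimension $f$ at $z$. Let $F$ be a common component through $z$ of dimension $f$.

By Lemma \ref{lem-mult}(1), for sufficiently divisible $k$ there is a linear system $\mathcal H\subset|kP|$ with base locus $\Bs_{3a}(z)$ whose members have multiplicity at least $2ak$ along $F$. Then $F$ is a component of the intersection of $N-f$ general members. The refined B\'ezout inequality gives
\begin{equation}\label{eq-bezout}
(2a)^{N-f}(P^f\cdot F)\leq P^N.
\end{equation}
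For $C_N$ large, this gives the required estimate and excludes $f=0$.

Let $y\in F$ be very general; it is then very general in $Z$. The divisors in $\frac1k\mathcal H$ have multiplicity greater than $a$ at $y$, so $\Bs_a(y)\subset\Bs_{3a}(z)$. The right side equals $F$ near $y$, and the left side has dimension $f$ at $y$. Hence $F$ is the only component of $\Bs_a(y)$ through $y$. Sending a very general point $y$ to this unique component defines a rational map to the Chow variety of $Z$, whose fibre through $z$ is $F$.

Let $\tilde F\subset U$ be a component of the preimage of $F$, and let $G_0$ be its stabiliser. At the generic point of $\tilde F$, the variety $U$ is smooth and $U\to Z$ is \'etale. So $G_0$ acts faithfully on $\tilde F$ and $P^f\cdot\tilde F=|G_0|(P^f\cdot F)$. The lc threshold of $\mathcal H$ at this point is at most $N/(2ak)$. Averaging general members, we get $0\leq\Delta\sim_\Q cP$ on $U$, with $c\leq N/(2a)$, such that $(U,\Delta)$ is lc at the generic point of $\tilde F$ and $\tilde F$ is a component of its non-klt locus.

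After tie breaking, there is a unique lc place with centre $\tilde F$, and $c\leq N/a$. Subadjunction \cite[Theorem 4.2]{HMX14} then says that $cP-K_{\tilde F^\nu}$ is pseudo-effective on the normalisation $\tilde F^\nu$. So the canonical volume of a resolution of $\tilde F$ satisfies
$$\vol(\tilde F)\leq(N/a)^f\,|G_0|\,(P^f\cdot F)\leq|G_0|\,N^N\,P^N/a^N,$$
by \eqref{eq-bezout}. If $\tilde F$ is of general type, then $|G_0|\leq c_f\vol(\tilde F)$ for a constant $c_f$ depending only on $f$, by \cite[Theorem 1.1]{HMX13}. This bounds $a^N/P^N$, and hence $\gamma^N/P^N$, in terms of $N$. It is impossible for $C_N$ large.
\end{proof}

The next estimate produces high multiplicity on the diagonal quotient.

\begin{prop}\label{prop-diagonal}
Let $V$ be canonical of dimension $n\geq2$ with $K_V\sim0$. Let $G\subset\Aut(V)$ be an abelian group of order $r$ acting trivially on $H^0(K_V)$. Put $X=V/G$ and $Z=(V\times V)/G$, for the diagonal action. Let $L$ be an ample Cartier divisor on $X$, and let $P$ be the pullback of $L\boxtimes L$ by $Z\to X\times X$. Then
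$$\gamma(P)\geq\frac{(rL^n)^{1/n}}{8(n+1)}.$$
\end{prop}

\begin{proof}
Since $G$ fixes the volume form, $V\to X$ is \'etale in codimension one, $K_X\sim0$, and $X$ is canonical. Put $t=\frac14(rL^n)^{1/n}$. For large $k$, view $W=H^0(Z,kP)$ as a space of sections on $V\times V$. It is stable under $G\times G$, because $G$ is abelian. Since $Z\to X\times X$ has degree $r$,
$$w:=\dim W=\frac{r(L^n)^2}{(n!)^2}k^{2n}(1+o(1)).$$

\emph{Step 1: vanishing along the diagonal.} If an element of $W$ has order $j$ along the diagonal of $V\times V$, its leading term is $G$-invariant. So it is a section of $S^j\Omega(2kL)$ on $X_{\rm reg}$. By Lemma \ref{lem-tensor}(1), the sections of order at least $tk$ have codimension at most
$$\frac{(tk)^n}{n!}\cdot\frac{(2k)^nL^n}{n!}(1+o(1))=(2^{-n}+o(1))\,w.$$
Fix $k$ large. Then $W$ has a basis $s_1,\dots,s_w$ whose orders along the diagonal have sum at least $wtk/2$.

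\emph{Step 2: the Wronskian.} In local coordinates on $V_{\rm reg}\times V_{\rm reg}$, consider the determinants $\det(\partial^{\alpha_i}s_j)$, where $\alpha_1,\dots,\alpha_w$ are multi-indices. Let $e$ be the least value of $\sum|\alpha_i|$ for which such a determinant is not identically zero. At a very general point, non-zero elements of $W$ have order at most $k\gamma(P)$. So jets of this order are injective on $W$, and
$$e\leq wk\gamma(P).$$

The determinants with $\sum|\alpha_i|=e$ are the components of a global section $\sigma$. Namely, the top exterior power of the jet map is a section of an exterior power of a jet bundle. This bundle is filtered by total order, and $\sigma$ is the leading term. The graded piece containing $\sigma$ is a natural direct summand of a sum of copies of $\Omega_{V\times V}^{\otimes e}(wkP)$. By naturality, $G\times G$ acts on $\sigma$ through the character $\det W$. By Step 1, $\sigma$ has order at least $wtk/2-e$ along the diagonal.

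\emph{Step 3: descent to $X$.} Restrict $\sigma$ to $\{x\}\times V$ for very general $x$. There $\Omega_{V\times V}$ is the sum of $\Omega_V$ and a trivial bundle, compatibly with the action of $1\times G$. A non-zero component of $\sigma$ is therefore a $G$-semi-invariant section $\tau$ of $\Omega_V^{\otimes e'}(wkL)$, with $e'\leq e$. Its order at $x$ is at least $wtk/2-e$. The section $\tau^{\otimes r}$ is invariant, so it descends to $X_{\rm reg}$. Lemma \ref{lem-tensor}(2) gives
$$wtk/2-e\leq wk\gamma(L)+(n-1)e.$$
Thus $t/2\leq\gamma(L)+n\gamma(P)$. Pulling back divisors from $X$ shows that $\gamma(L)\leq\gamma(P)$, and the result follows.
\end{proof}

\begin{prop}\label{prop-primitive}
Let $V$ be a primitive $G$-model of dimension $n$ with $K_V\sim0$ and $q(V)=0$. Suppose that $G$ is abelian and acts trivially on $H^0(K_V)$. Then $|G|$ is bounded in terms of $n$.
\end{prop}

\begin{proof}
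We may assume $n\geq2$, and we keep the notation of Proposition \ref{prop-diagonal}. We write $x\ll y$ if $x\leq Cy$ with $C$ depending only on $n$.

First we claim that
\begin{equation}\label{eq-balanced}
\gamma(L)^n\ll L^n.
\end{equation}
If $\gamma(L)^n>C_nL^n$, then Proposition \ref{prop-dichotomy} gives $X\dashrightarrow S$ with $\dim S>0$ whose fibres in $V$ are not of general type. The strict pullback of a general very ample divisor on $S$ has positive Iitaka dimension, so it is big by primitivity. This contradicts Lemma \ref{lem-big}.

Next, $P^{2n}=\binom{2n}{n}r(L^n)^2$, while $\gamma(P)^n\gg rL^n$ by Proposition \ref{prop-diagonal}. So $\gamma(P)^{2n}/P^{2n}\gg r$. We may therefore assume that Proposition \ref{prop-dichotomy} applies to the terminal variety $V\times V$. We obtain $h\colon Z\dashrightarrow S$, with very general fibre $F$ of dimension $f<2n$, such that
\begin{equation}\label{eq-fibre}
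\gamma(P)^{2n-f}(P^f\cdot F)\ll r(L^n)^2.
\end{equation}

We show that $h$ factors through one of the two projections $Z\to X$. Let $D$ be the strict pullback to $V\times V$ of a general very ample divisor on $S$. Since $q(V)=0$, we have $\Cl(V\times V)=\Cl(V)\oplus\Cl(V)$. Write $D\sim D_1\boxtimes D_2$. Then $H^0(D)=H^0(D_1)\otimes H^0(D_2)$, so we may take $D_i\geq0$. The classes of the $D_i$ are $G$-invariant. Hence $rD_i\sim\sum_gg^*D_i$ is the pullback of an effective divisor on $X$. Thus $D_i$ is $\Q$-Cartier and $\kappa(D_i)\in\{0,n\}$.

By Lemma \ref{lem-big}, $D$ is not big. So we may assume $\kappa(D_1)=0$. Then all ratios of sections of $D$ are functions on the second factor. The functions coming from $S$ are also $G$-invariant, so $h$ factors as $Z\to X\dashrightarrow S$.

Let $F_2$ be the fibre of $X\dashrightarrow S$ corresponding to $F$. It has dimension $j=f-n<n$, and $F$ is the preimage of $X\times F_2$ in $Z$. Therefore $P^f\cdot F=r\binom fnL^n(L^j\cdot F_2)$. By \eqref{eq-fibre} and Lemma \ref{lem-mult}(2),
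$$\gamma(P)^{n-j}(L^j\cdot F_2)\ll L^n\ll\gamma(L)^{n-j}(L^j\cdot F_2).$$
Hence $\gamma(P)\ll\gamma(L)$. Together with \eqref{eq-balanced} this gives
$$rL^n\ll\gamma(P)^n\ll\gamma(L)^n\ll L^n,$$
so $r$ is bounded.
\end{proof}

\subsection{Non-primitive models}
Let $\cA$ be an abelian scheme over a smooth curve $U$, not necessarily complete. Its \emph{height} is the degree of the divisor \eqref{eq-L2} on the completion of $U$. It is additive in products and invariant under isogeny. For semistable $\cA$ it is the degree of the Hodge bundle. No bound on the genus of $U$ is needed in the next lemma.

\begin{lem}\label{lem-torsion}
Let $\cA\to U$ have relative dimension $g$ and height at most $h$. Suppose that the monodromy on the first homology $\Lambda$ of a fibre has no non-zero invariants. Then the number of torsion sections is bounded in terms of $g$ and $h$.
\end{lem}

\begin{proof}
Replacing $\cA$ by $(\cA\times\cA^\vee)^4$, we may assume by Zarhin's trick that it is principally polarised. Let $\Gamma\subset Sp(\Lambda)$ be the monodromy group, and let $\Gamma'$ be the kernel of its action on $\Lambda/3\Lambda$. The corresponding cover $U'\to U$ has bounded degree, and $\cA$ is semistable over its completion. This completion maps to the minimal compactification of the fine moduli space with level $3$ structure. The Hodge bundle is ample there \cite{FC}, and its pullback has bounded degree.

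If the map is constant, then $\Gamma'=1$. Otherwise its image is a curve of bounded degree, and the map has bounded degree onto its image. Such curves form a family of finite type. By generic topological triviality and noetherian induction, the monodromy groups over the normalisations of their interior parts form finitely many conjugacy classes in $Sp(\Lambda)$. These groups are finitely generated, and $\Gamma'$ has bounded index in one of them. So $\Gamma'$ belongs to finitely many conjugacy classes.

Consequently the fixed subgroup of $\Gamma'$ in $\Lambda\otimes\R/\Z$ has a bounded number of components. The finite group $\Gamma/\Gamma'$ acts on its identity component. The fixed subgroup of this action is finite because $\Lambda^\Gamma=0$, so it has bounded order by Lemma \ref{lem-group}(1). Hence $(\Lambda\otimes\R/\Z)^\Gamma$, which is the group of torsion sections, has bounded order.
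\end{proof}

\begin{prop}\label{prop-fibred}
Assume Theorem \ref{thm-groups} in dimension less than $d$. Let $(X,B)$ be a non-primitive $G$-model of dimension $d$ with $q(X)=0$ and $m(K_X+B)\sim0$. Then $|G|$ is bounded in terms of $d$ and $m$.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of a fibration.} Let $(\bar X,\bar B)$ be the quotient. Let $b$ be the least positive Iitaka dimension of an effective divisor $D$ on $\bar X$. If $b=d$, put $\bar Y=\bar X$; in this case $B\neq0$.

If $b<d$, replace $\bar X$ by a $\Q$-factorial good minimal model of $(\bar X,\bar B+\eta D)$ for small $\eta>0$, and replace $X$ by its normalisation in $\CC(X)$. We push forward the boundaries. The pairs remain klt with the same indices, and we no longer need $X$ to be terminal. As we have made a birational contraction, no smaller positive Iitaka dimension appears. Now $D$ defines a contraction $\bar X\to\bar Y$ with $\dim\bar Y=b$.

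In both cases let $X\to Y\to\bar Y$ be the Stein factorisation. Let $H$ be the image of $G$ in $\Aut(Y)$ and $G_1$ the kernel. Then $\bar Y=Y/H$ and $q(Y)=0$.

\emph{Step 2: $H$ is bounded.} By Theorems \ref{thm-input}(3) and \ref{thm-acc}, the generalised pair $(\bar Y,B_{\bar Y}+M_{\bar Y})$ induced by $(\bar X,\bar B)$ is generalised $\epsilon$-lc, with $\epsilon=\epsilon(d,m)>0$. Let $R=\sum(1-1/e_E)E$ be the branch divisor of $Y\to\bar Y$. The pullback of $E$ to $X$ has multiplicities at least $e_E$ over the generic point of $E$, so its lc threshold there is at most $1/e_E$. Hence $R\leq B_{\bar Y}$.

Pass to a small $\Q$-factorialisation of $\bar Y$. There $B_{\bar Y}-R+M_{\bar Y}$ is pseudo-effective, and it is numerically equivalent to $-(K_{\bar Y}+R)$. We get two cases.
\begin{enumerate}
\item $K_{\bar Y}+R\equiv0$. Let $Y'$ be the normalisation of this model in $\CC(Y)$. It is klt with $K_{Y'}\equiv0$, hence $K_{Y'}\sim_\Q0$. We have $b<d$, since otherwise $B=0$. As $q(Y')=0$, the group $H$ is bounded by induction.

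\item $K_{\bar Y}+R$ is not pseudo-effective. By \cite{BCHM}, an MMP ends with a Mori fibre space $\bar Y'\to S$. We claim that $S$ is a point. If not, let $D'$ be the strict pullback to $\bar X$ of a general very ample divisor on $S$. A rational function with poles only along $D'$ comes from $\bar Y$. Every prime divisor of $\bar Y'$ is dominated by a divisor of $\bar X$. So the poles of the function on $\bar Y'$ are vertical over $S$, and it comes from $S$. Thus $0<\kappa(D')=\dim S<b$, a contradiction.

So $(\bar Y',R')$ is log Fano, where $R'$ is the pushforward of $R$. It is $\epsilon$-lc, because the MMP is crepant for the generalised pair. Its normalisation $Y'$ in $\CC(Y)$ is an $\epsilon$-lc Fano variety, and
$$(-K_{Y'})^b=|H|\cdot(-(K_{\bar Y'}+R'))^b.$$
By Theorem \ref{thm-bab}, $H$ is bounded.
\end{enumerate}

In both cases there is a general complete intersection curve $C$ of very ample divisors on $Y'$ such that $-K_{Y'}\cdot C$ is bounded. The canonical bundle formula for $(X,B)\to Y$ pushes forward to $K_{Y'}+B_{Y'}+M_{Y'}\sim_\Q0$ with $B_{Y'}\geq0$. So $M_{Y'}\cdot C$ is bounded above.

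\emph{Step 3: $G_1$ is bounded.} We may assume $b<d$. The group $G_1$ acts faithfully on the geometric generic fibre of $X\to Y$. The groups $\Aut^0$ of the fibre pairs form an abelian scheme $\cA$ over a smooth dense open set $U\subset Y'$. By induction, a subgroup of bounded index in $G_1$ consists of torsion sections of $\cA$. It suffices to check the hypotheses of Lemma \ref{lem-torsion} over $C\cap U$.

By Theorem \ref{thm-alb}, $\cA$ is isogenous to the relative Albanese scheme. Since $q(X)=0$, the global invariant cycle theorem on a resolution of $X$ shows that its monodromy has no non-zero invariants. The same holds over $C\cap U$, because $\pi_1(C\cap U)\to\pi_1(U)$ is surjective.

As $C$ is general, $M_{Y'}\cdot C$ is the degree of the moduli divisor of the family restricted to $C$. After a finite base change of $C$, Theorem \ref{thm-alb} gives a finite \'etale cover of the generic fibre of the form $\cA\times(F,B_F)$. The form $\omega$ in \eqref{eq-L2} pulls back to a product of forms on the two factors. Up to a constant, its integral is the product of their integrals. So the moduli divisor is the sum of those of $\cA$ and of $(F,B_F)$. The latter has non-negative degree. Hence the height of $\cA$ over $C\cap U$ is at most $M_{Y'}\cdot C$, which is bounded.
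\end{proof}

\subsection{Proof of Theorem \ref{thm-groups}}
\begin{proof}[Proof of Theorem \ref{thm-groups}]
We use induction on $d$; the case $d=0$ is trivial. By Theorem \ref{thm-input}(2) we may fix $m$ with $m(K_X+B)\sim0$. This is preserved by B-birational maps, so by Lemma \ref{lem-model} we may assume that $(X,B)$ is a $G$-model. Put $A=\Aut^0(X,B)$. We treat four cases in turn.
\begin{enumerate}
\item $q(X)>0$. Write $X=(A\times F)/K_0$ as in Theorem \ref{thm-alb}. By Minkowski's theorem, after passing to a subgroup of bounded index we may assume that $G$ acts on $\Alb(X)$ by translations. Then $G$ commutes with $A$. The kernel $K$ of $GA\to\Alb(X)$ is finite and $KA=GA$, so $[G:G\cap A]\leq|K|$.

The group $K$ acts faithfully on $F$, since $X=A\cdot F$. Put $A_F=\Aut^0(F,B_F)$. By induction $K\cap A_F$ has bounded index in $K$. As $K_0$ is central in $K$, this intersection lies in the subgroup of $A_F$ fixed under conjugation by $K_0$. The identity component of that subgroup acts faithfully on $X$ over $\Alb(X)$. It is therefore trivial, as $A\to\Alb(X)$ is an isogeny. Lemma \ref{lem-group}(1) now bounds $|K\cap A_F|$, and hence $|K|$.

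\item $q(X)=0$ and $B\neq0$. This is covered by Proposition \ref{prop-fibred}.

\item $q(X)=0$, $B=0$ and $K_X\sim0$. By Theorem \ref{thm-input}(2) applied to the quotient pair, the character of $G$ on $H^0(K_X)$ has bounded order. So we may assume that it is trivial. By Lemma \ref{lem-group}(2) we may also assume that $G$ is abelian. Take a $G$-model for this smaller group. Then either Proposition \ref{prop-primitive} or Proposition \ref{prop-fibred} applies.

\item $q(X)=0$ and $B=0$ in general. Let $V\to X$ be the index one cover, with group $\mu_l$. The action of $G$ lifts to a finite group $\tilde G\subset\Aut(V)$ in which $\mu_l$ is central. By cases (1) and (3), $\tilde G\cap\Aut^0(V)$ has bounded index in $\tilde G$. It lies in the subgroup of $\Aut^0(V)$ fixed by $\mu_l$. The identity component of that subgroup acts on $X$ with finite kernel, so it is trivial because $A=0$. We conclude by Lemma \ref{lem-group}(1).\qedhere
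\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) A good minimal model of $X$ is terminal with $K\sim_\Q0$, so all its birational self-maps are B-birational. Apply Theorem \ref{thm-groups}.

(2) By the Beauville--Bogomolov theorem \cite{Bea}, there is an \'etale Galois cover $A\times Y\to X$ with $A$ abelian and $Y$ simply connected. Let $G$ be its group. We have $\Aut^0(A\times Y)=A$, so $(A/(G\cap A))\times Y\to X$ is Galois of bounded degree. Thus $\pi_1(X)$ is an extension of a group of bounded order by $\Z^k$ with $k\leq2d$. There are finitely many such extensions, by the Jordan--Zassenhaus theorem and the finiteness of the second cohomology group.
\end{proof}

\subsection{Proof of Theorem \ref{thm-T}}
\begin{proof}[Proof of Theorem \ref{thm-T}]
Put $A=\Aut^0(X,B)$ and $T=T(X,B)$. The group $\Cl^\tau(X)/\Pic^0(X)$ is finitely generated and torsion, hence finite. The pullback $\Cl^\tau(X)\to\Pic^0(A)$ restricts to an isogeny on $\Pic^0(X)$, by Theorem \ref{thm-alb}. So $T$ is finite and $\Cl^\tau(X)=T+\Pic^0(X)$.

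The group $T$ defines a surjection $\pi_1(X_{\rm reg})\to G={\rm Hom}(T,\CC^*)$. Let $(X',B')\to(X,B)$ be the corresponding cover. It is \'etale in codimension one, so $(X',B')$ is a klt log Calabi-Yau pair with $B'\in\Phi$. By the definition of $T$, the image of $\pi_1(A)$ in $G$ is trivial. Hence the action of $A$ lifts to $X'$ and commutes with $G$.

Put $A'=\Aut^0(X',B')$, and let $A''$ be the identity component of the subgroup $(A')^G$ fixed under conjugation. Descent to $X$ gives a homomorphism $A''\to A$ with kernel $G\cap A''$. The lifted action is a section of it. As $A''$ is connected, $G\cap A''=1$. Since $G$ is abelian, $G\cap A'\subset(A')^G$, so $G\cap A'$ embeds in $(A')^G/A''$. This group has bounded order by Lemma \ref{lem-group}(1). By Theorem \ref{thm-groups}, $[G:G\cap A']$ is bounded as well. Thus $|T|=|G|$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm-lc}}
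In the last two proofs we use the following observation. A step of an MMP takes a numerically trivial divisor to a numerically trivial divisor, and the two have the same pullback to a common resolution. By \ref{ss-pairs}, we may therefore check the conclusions after running an MMP. The MMP is also crepant for $K_X+B+M$.

\begin{proof}[Proof of Theorem \ref{thm-lc}]
We use induction on $d$. Passing to a $\Q$-factorial dlt model, we may assume that $X$ is $\Q$-factorial and klt. In (2) we may assume that $\Phi$ is finite, by Theorem \ref{thm-acc}. Note that $M$ is pseudo-effective.

If $K_X$ is pseudo-effective, then $K_X\equiv0$ and $B=0$. The divisor $D$ in (1), or $pD$ in (2), is then integral. We apply Theorem \ref{thm-T} to $(X,0)$.

Otherwise a $K_X$-MMP ends with a Mori fibre space $f\colon X\to Y$. By \ref{ss-cbf}, $Y$ carries a generalised lc pair with $K_Y+B_Y+M_Y\equiv0$. In (1), the contraction theorem shows that $D$ remains Cartier during the MMP and that $D\sim f^*D_Y$ with $D_Y$ Cartier. In (2), Theorem \ref{thm-mfs}(2) gives $lD\sim lf^*(K_Y+B_Y+M_Y)$ with bounded data on $Y$. In both cases the result follows by induction.
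\end{proof}

\subsection{Proof of the main result (Theorem \ref{thm-main})}
\begin{proof}[Proof of Theorem \ref{thm-main}]
We use induction on $d$. After a small modification we may assume that $X$ is $\Q$-factorial, and then $X$ is $\epsilon$-lc. If $K_X$ is pseudo-effective, then $K_X\equiv0$, and we apply Theorem \ref{thm-T} to $(X,0)$. Otherwise, after a $K_X$-MMP we have a Mori fibre space $f\colon X\to Y$.

Its geometric generic fibre $F$ is an $\epsilon$-lc Fano variety. So $D|_F$ is torsion, say of order $r$. The associated cyclic cover is an $\epsilon$-lc Fano variety of anticanonical volume $r\vol(-K_F)$. By Theorem \ref{thm-bab}, $r$ is bounded. Therefore $rD\sim D'$ for an integral divisor $D'$ which is vertical over $Y$. If $Y$ is a point, we are done.

Otherwise $D'=f^*D_Y$ for a $\Q$-divisor $D_Y\equiv0$ on the $\Q$-factorial variety $Y$, since $f$ is extremal. By Theorem \ref{thm-mfs}(1), $(Y,B_Y+M_Y)$ is generalised $\delta$-lc with $\delta=\delta(d,\epsilon)>0$. In particular, for every prime divisor $E$ on $Y$, the multiplicities of $f^*E$ over its generic point are at most $1/\delta$. Hence $\lfloor1/\delta\rfloor!\,D_Y$ is integral. By induction, a bounded multiple of this divisor is Cartier and lies in $\Pic^0(Y)$. Pulling back to $X$ proves the theorem.
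\end{proof}

\begin{thebibliography}{99}

\bibitem{Amb04} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004).

\bibitem{Amb05} F. Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).

\bibitem{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem{B19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).

\bibitem{B21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem{B23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023).

\bibitem{Bfib} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

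\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BZ} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES 123 (2016).

\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).

\bibitem{CP} F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem{Fal} G. Faltings, \emph{Arakelov's theorem for abelian varieties}, Invent. Math. 73 (1983).

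\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Fil} S. Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa 21 (2020).

\bibitem{FM} S. Filipazzi and J. Moraga, \emph{Strong $(\delta,n)$-complements for semi-stable morphisms}, Doc. Math. 25 (2020).

\bibitem{HMX13} C. Hacon, J. M\textsuperscript{c}Kernan and C. Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).

\bibitem{HMX14} C. Hacon, J. M\textsuperscript{c}Kernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).

\bibitem{HLS} Z. Hu, K. Liu and Y. Shen, \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.

\bibitem{HK} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem{JL} C. Jiang and H. Liu, \emph{Boundedness of log pluricanonical representations of log Calabi-Yau pairs in dimension 2}, arXiv:2002.11928.

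\bibitem{Muk} S. Mukai, \emph{Finite groups of automorphisms of K3 surfaces and the Mathieu group}, Invent. Math. 94 (1988).

\bibitem{OAI} OpenAI, \emph{Uniform indices for semi-log-canonical log Calabi--Yau pairs}, preprint (2026), github.com/openai/math.

\bibitem{PS} Yu. Prokhorov and C. Shramov, \emph{Jordan property for groups of birational selfmaps}, Compos. Math. 150 (2014).

\bibitem{JXu} J. Xu, \emph{Homogeneous fibrations on log Calabi-Yau varieties}, Manuscripta Math. 162 (2020).

\bibitem{Xu} Y. Xu, \emph{Some results about the index conjecture for log Calabi-Yau pairs}, arXiv:1905.00297.

\end{thebibliography}

\end{document}
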